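\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand\Tr{\operatorname{Tr}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Vol{\operatorname{Vol}}
\newcommand\Rm{\operatorname{Rm}}
\newcommand\Ric{\operatorname{Ric}}
\newcommand\inj{\operatorname{inj}}
\newcommand\conj{\operatorname{conj}}
\newcommand\Hess{\operatorname{Hess}}
\newcommand\Id{\operatorname{Id}}
\newcommand\CAT{\operatorname{CAT}}
\newcommand\CI{\mathcal{C}^{\infty}}
\newcommand\cU{\mathcal{U}}
\newcommand\cM{\mathcal{M}}
\newcommand\cR{\mathcal{R}}
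\newcommand\bbR{\mathbb{R}}
\newcommand\bbS{\mathbb{S}}
\newcommand\bbH{\mathbb{H}}
\newcommand\eps{\varepsilon}

\begin{document}

\title[Isospectral compactness under an upper curvature bound]{Compactness of isospectral sets up to dimension six under an upper curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that isospectral closed manifolds of dimension at most six with sectional curvature bounded above form a compact set in the smooth topology. This covers all nonpositively curved manifolds in these dimensions, and it extends to relatively isospectral complete manifolds. No lower bound on the curvature or on the injectivity radius is assumed. In arbitrary dimension, we show that such a family can fail to be compact only if arbitrarily small balls have a definite excess of volume.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

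The spectrum of the Laplacian does not determine a Riemannian manifold, but it may still confine it to a compact set. Following work of Melrose \cite{Mel} on planar domains, Osgood, Phillips and Sarnak \cite{OPS} proved this for closed surfaces. Their theorem was carried over to surfaces hyperbolic near infinity by Borthwick and Perry \cite{BP}. Albin, Aldana and Rochon \cite{AAR} then treated surfaces with funnels, cusps and boundary, and introduced the notion of relative isospectrality used below.

In dimension three, compactness was proved in a conformal class by Chang and Yang \cite{CY}, under a lower bound on the lengths of closed geodesics by Anderson \cite{And}, and under negative sectional curvature or a lower Ricci bound by Brooks, Perry and Petersen \cite{BPP}. Very recently Li, Wu and Zhou \cite{LWZ} removed all hypotheses. The proofs in dimension three rest on the heat invariant $a_2$, which bounds the curvature in $L^2$. That norm is stronger than the scale invariant norm $L^{n/2}$ only if the dimension $n$ is less than four.

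Accordingly, much less is known for $n\ge4$. Compactness has been obtained by assuming a two-sided bound on the curvature, pointwise or in an integral sense, as in Zhou \cite{Zhou} and Brooks--Glezen \cite{BG}, or by fixing a conformal class and adding curvature hypotheses, as in Chen--Xu \cite{CX}. For negatively curved manifolds, the conclusion of \cite{BPP} weakens from compactness to finiteness of topological types as soon as $n\ge4$. The same happens for the non-compact manifolds of \cite{BP}, where the loss is attributed to the heat invariants not controlling the curvature. We will see that they do control it, up to dimension six.

We treat closed and non-compact manifolds together. All manifolds in the statements below are complete, connected and without boundary.

\begin{definition}[after \cite{AAR}]
Riemannian $n$-manifolds $(M_i,g_i)$ are \textbf{isospectral relative to $\cU_\infty$} if there are compact smooth domains $K_i\subset M_i$ whose complements are identified isometrically with one Riemannian manifold $\cU_\infty$, and if
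\[
\Tr\bigl(e^{-t\Delta_{g_i}}-e^{-t\Delta_{g_j}}\bigr)=0\qquad\text{for all } t>0 \text{ and all } i,j.
\]
\end{definition}

The difference is of trace class by \cite{Bun,Car}. We allow $\cU_\infty=\emptyset$, in which case the $M_i=K_i$ are closed manifolds with the same spectrum.

\begin{definition}
Such a family is \textbf{precompact} if the following holds whenever $\cU'_\infty$ is obtained from $\cU_\infty$ by removing a collar of its boundary, however thin. Every sequence in the family has a subsequence $(M_{i_k},g_{i_k})$ for which there are a Riemannian manifold $(M,g_\infty)$ and diffeomorphisms $\phi_k:M\to M_{i_k}$, with $\phi_k\circ\phi_l^{-1}=\Id$ on $\cU'_\infty$, such that $\phi_k^*g_{i_k}\to g_\infty$ in $\CI$.
\end{definition}

Our main result is the following. We write $\sec$ for the sectional curvature.

\begin{maintheorem}\label{thm:main}
Let $(M_i,g_i)$ be a family of manifolds of dimension $3\le n\le 6$, isospectral relative to $\cU_\infty$. If there is a constant $\kappa$ such that $\sec\le\kappa$ on every $K_i$, then the family is precompact.
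\end{maintheorem}

Eigenvalues and curvature bounds pass to smooth limits, so we obtain in particular:

\begin{maincorollary}
In dimensions $4$, $5$ and $6$, the closed nonpositively curved manifolds with a given spectrum form a compact set in the $\CI$ topology, modulo isometries.
\end{maincorollary}

Theorem~\ref{thm:main} also applies to the isophasal negatively curved families of \cite{BP}, since the scattering phase determines the relative heat trace. In dimensions $4$, $5$ and $6$ it turns their topological finiteness into smooth compactness.

Part of the argument works in every dimension. Let $\omega_n$ be the volume of the Euclidean unit ball, and define the \emph{density} of a family by
\[
\vartheta=\limsup_{r\to0}\ \sup\Bigl\{\frac{\Vol B(x,r)}{\omega_nr^n}\ :\ x\in M_i,\ d(x,K_i)\le1,\ i \text{ arbitrary}\Bigr\}.
\]

\begin{maintheorem}\label{thm:all}
For every $n\ge2$ there is $\eta(n)>0$ with the following property. A family of $n$-manifolds, isospectral relative to $\cU_\infty$ and with $\sec\le\kappa$ on every $K_i$, is precompact if and only if $\vartheta<1+\eta(n)$.
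\end{maintheorem}

One consequence, again in every dimension, is that a Gromov--Hausdorff limit of such closed manifolds is attained smoothly whenever the limit is itself a smooth Riemannian $n$-manifold (Corollary~\ref{cor:GH}).

Below dimension six the pointwise hypothesis can be relaxed to an integral one, which is then also necessary. Let $\sec_+(x)$ be the positive part of the largest sectional curvature at $x$.

\begin{maintheorem}\label{thm:int}
If $n\le5$, a family isospectral relative to $\cU_\infty$ is precompact if and only if $\sup_i\int_{K_i}\sec_+^3<\infty$.
\end{maintheorem}

These results fall short of the full problem. We do not know whether the hypothesis on the curvature can be dropped for $n\ge4$, nor whether Theorem~\ref{thm:main} holds for $n\ge7$.

The proof has three new steps. First, the cubic part of the heat invariant $a_3$ has a definite sign on nonpositively curved tensors, in every dimension, and this sign agrees with that of the quadratic part. An upper curvature bound therefore lets one hear the $L^3$ norm of the whole curvature tensor. Second, under an upper curvature bound, a small excess of volume makes the curvature small in a scale invariant Morrey norm. This allows us to absorb the nonlinear terms in the higher heat invariants, and gives Theorem~\ref{thm:all}. Third, for $n\le6$ the $L^3$ bound rules out any excess of volume. In the critical dimension six, the curvature could a priori concentrate at isolated points. We show that a suitable blow-up at such a point is a flat cone, and a flat cone with connected link cannot have more volume than $\bbR^n$. The lower bound on the injectivity radius used throughout comes from the wave trace argument of \cite{LWZ}.

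\section{The wave trace and the injectivity radius}

The wave trace of a closed manifold is the distribution $\Tr\cos(t\sqrt\Delta)$, and its heat invariants are defined by
\[
\Tr e^{-t\Delta}\sim(4\pi t)^{-n/2}\sum_{k\ge0}a_kt^k .
\]
Since $e^{-t\Delta}=(4\pi t)^{-1/2}\int e^{-s^2/4t}\cos(s\sqrt\Delta)\,ds$, the heat invariants depend only on the wave trace near $0$. In particular, so does the volume $a_0$. From now until the last section, closed manifolds need not be connected.

We begin by closing up the ends, with a doubling construction like the one in \cite{BP}.

\begin{lemma}\label{lem:double}
Let $(M_i,g_i)$ be isospectral relative to $\cU_\infty$. There are closed manifolds $\widehat M_i$ whose wave traces all agree on $(-1,1)$, and such that $\widehat M_i$ is the union of two isometric copies of $\{x\in M_i: d(x,K_i)\le3\}$ and of a piece independent of $i$.
\end{lemma}

\begin{proof}
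Choose a compact smooth domain $\Omega\subset M_1$ containing the $4$-neighborhood of $K_1$, and let $\Omega_i=K_i\cup(\Omega\setminus K_1)\subset M_i$. Make the metric a product near $\partial\Omega_i$, in the same way for all $i$ and without changing it on the $3$-neighborhood of $K_i$. Let $\widehat M_i$ be the double of $\Omega_i$.

By \cite{Car}, each pair $\Delta_{g_i},\Delta_{g_j}$ has a spectral shift function $\xi$, so that $\Tr(f(\Delta_{g_i})-f(\Delta_{g_j}))=\pm\int f'\xi$ for Schwartz functions $f$. Our hypothesis says that the Laplace transform of $\xi$ vanishes, so $\xi=0$.

Let $\chi$ be even, with Fourier transform in $\CI_c((-1,1))$. By finite propagation speed, the kernel of $\chi(\sqrt\Delta)$ at $(x,x)$ depends only on the metric in $B(x,1)$. Hence the difference of the traces of $\chi(\sqrt\Delta)$ on $\widehat M_i$ and $\widehat M_j$ is twice $\Tr(\chi(\sqrt{\Delta_{g_i}})-\chi(\sqrt{\Delta_{g_j}}))$, which is zero.
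\end{proof}

The next proposition is due to Li, Wu and Zhou \cite{LWZ} for $n=3$. Their argument works in any dimension, and we include it for completeness. We write $\conj$ for the conjugate radius.

\begin{proposition}\label{prop:inj}
Given a family of closed $n$-manifolds whose wave traces agree on $(-1,1)$, there is $T>0$ such that every member satisfies
\[
2\inj\ge\min(T,\conj).
\]
\end{proposition}

\begin{proof}
Fix a member $M$ and $R<\conj(M)$. Let $F(t,x,y)$ be the kernel obtained by integrating $\sin(t\sqrt\Delta)/\sqrt\Delta$ a large number $m$ of times from $t=0$. It is continuous, and $\partial_t^{m+1}\int_MF(t,x,x)\,dx$ is the wave trace for $t>0$.

The map $\exp_x$ is a local isometry from the ball $\{|v|<R\}\subset T_xM$, equipped with the pulled back metric. By finite propagation speed,
\begin{equation}\label{eq:loops}
F(t,x,x)=\sum_{\exp_xv=x,\ |v|\le t}\widetilde F(t,x,v),\qquad 0<t<R,
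\end{equation}
where $\widetilde F(t,x,\cdot)$ is the corresponding kernel on this ball with source at the origin. Hadamard's parametrix \cite[\S17.4]{Hor} shows that $\widetilde F(t,x,0)$ is smooth for $0<t<R$. It also shows that, for $|v|$ in a compact subset of $(0,R)$,
\begin{equation}\label{eq:front}
\widetilde F(t,x,v)=c(x,v)\,(t-|v|)_+^{\alpha}\bigl(1+O(t-|v|)\bigr),\qquad \alpha=m-\tfrac{n-1}2,
\end{equation}
with $c$ continuous and positive. Applying \eqref{eq:loops} to one member of the family, we find $T\in(0,1)$ such that the common wave trace is smooth on $(0,T)$.

Suppose that some member has $\ell=2\inj<\min(T,\conj)$, and take $R>\ell$. Every geodesic loop has length at least $\ell$, and by Klingenberg's lemma there is a closed geodesic of length $\ell$, through a point $x_0$. Let $G(t)$ be the integral over $M$ of the terms of \eqref{eq:loops} with $v\ne0$. Then $G$ is smooth near $\ell$ and vanishes for $t\le\ell$, so it vanishes to infinite order at $\ell$.

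On the other hand, for $t=\ell+u$ with $u>0$ small, all terms of $G(t)$ are nonnegative by \eqref{eq:front}. Since $\ell<\conj$, the implicit function theorem gives a geodesic loop at each $x$ near $x_0$, of length at most $\ell+C\,d(x,x_0)$. Integrating over $d(x,x_0)\le u/2C$ gives $G(\ell+u)\ge c\,u^{\alpha+n}$, a contradiction.
\end{proof}

If $\sec\le\kappa$ with $\kappa>0$, then $\conj\ge\pi/\sqrt\kappa$. So the proposition gives a uniform lower bound on the injectivity radius.

\section{The sign of the third heat invariant}

Our convention is that $R_{ijij}$ is the sectional curvature $K_{ij}$ of the plane spanned by orthonormal vectors $e_i,e_j$. We write $\rho$ for the Ricci tensor and $\tau$ for the scalar curvature. On a closed manifold, Sakai's formula \cite{Sak} (see also \cite{Gil}) reads
\begin{equation}\label{eq:a3}
45360\,a_3=\int_M\Bigl(-7|\nabla\Rm|^2-26|\nabla\rho|^2-142|\nabla\tau|^2+P(\Rm)\Bigr),
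\end{equation}
where
\begin{multline*}
P(\Rm)=35\tau^3-42\tau|\rho|^2+42\tau|\Rm|^2-36\rho_{ij}\rho_{jk}\rho_{ki}\\
+20\rho_{ik}\rho_{jl}R_{ijkl}-8\rho_{ij}R_{iabc}R_{jabc}+24R_{ijkl}R_{klpq}R_{pqij}.
\end{multline*}
As a check on the signs, this gives the known values $a_3/\Vol=\frac4{315},\frac16,\frac{74}{63}$ for $\bbS^2,\bbS^3,\bbS^4$.

\begin{lemma}\label{lem:cubic}
Let $\Rm$ be an algebraic curvature tensor on $\bbR^n$ with nonnegative sectional curvature. Then $|\Rm|\le C(n)\tau$ and
\[
P(\Rm)\ge5\tau^3+22\,\tau|\Rm|^2 .
\]
\end{lemma}

\begin{proof}
We first show that the curvature operator $\cR$ on $2$-forms satisfies $\cR\ge-\tau/3$, by a polarization argument of the kind used by Berger for pinched metrics. Put $k(x,y)=\Rm(x,y,x,y)\ge0$. As $k(x,\cdot)$ is a nonnegative quadratic form, $2|\Rm(x,y,x,w)|\le k(x,y)+k(x,w)$. Using this with $x\pm z$ in place of $x$ gives
\[
2\,|\Rm(x,y,z,w)+\Rm(z,y,x,w)|\le k(x,y)+k(z,y)+k(x,w)+k(z,w).
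\]
By the Bianchi identity, $3R_{1234}=(R_{1234}+R_{3214})-(R_{2134}+R_{3124})$. Therefore
\[
3|R_{1234}|\le K_{12}+K_{34}+\tfrac12(K_{13}+K_{14}+K_{23}+K_{24}).
\]
The same derivation applies to $se_1,se_2,s^{-1}e_3,s^{-1}e_4$. Optimizing in $s$, we may replace $K_{12}+K_{34}$ by $2\sqrt{K_{12}K_{34}}$.

A unit $2$-form can be written $\alpha=\sum_i\alpha_i\,e_{2i-1}\wedge e_{2i}$ in some orthonormal basis, with $\sum\alpha_i^2=1$. Let $k_i=K_{2i-1,2i}$, and let $\Sigma$ be the sum of all the other $K_{pq}$ with $p<q$. Since $|\alpha_i\alpha_j|\le\frac12$ for $i\neq j$,
\[
\langle\cR\alpha,\alpha\rangle\ge-\tfrac23\Bigl(\sum_i|\alpha_i|\sqrt{k_i}\Bigr)^2-\tfrac16\Sigma\ge-\tfrac23\Bigl(\sum_ik_i+\Sigma\Bigr)=-\frac\tau3 .
\]
Together with $\tr\cR=\tau/2$, this gives $|\Rm|\le C(n)\tau$. It also gives
\[
R_{ijkl}R_{klpq}R_{pqij}=8\tr\cR^3\ge-\tfrac83\tau\tr\cR^2=-\tfrac23\tau|\Rm|^2 .
\]

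Now choose a basis diagonalizing $\rho$, with eigenvalues $\lambda_i$. Both $\lambda_i$ and $\tau-2\lambda_i$ are sums of sectional curvatures, so $0\le\lambda_i\le\tau/2$. Hence
\[
|\rho|^2\le\frac{\tau^2}2,\qquad \rho_{ij}\rho_{jk}\rho_{ki}\le\frac{\tau^3}4,\qquad \rho_{ij}R_{iabc}R_{jabc}\le\frac\tau2|\Rm|^2,
\]
while $\rho_{ik}\rho_{jl}R_{ijkl}=\sum\lambda_i\lambda_jK_{ij}\ge0$. Altogether,
\[
P(\Rm)\ge(35-21-9)\tau^3+(42-4-16)\tau|\Rm|^2. \qedhere
\]
\end{proof}

\begin{proposition}\label{prop:L3}
On every closed $n$-manifold,
\[
\int_M\bigl(|\nabla\Rm|^2+|\Rm|^3\bigr)\le C(n)\Bigl(|a_3|+\int_M\sec_+^3\Bigr).
\]
\end{proposition}

\begin{proof}
At each point write $\Rm=\sec_+\Rm_1-\Rm'$, where $\Rm_1$ is the curvature tensor of the unit sphere. Then $\Rm'$ has nonnegative sectional curvature, so $P(\Rm')\ge c|\Rm'|^3$ by Lemma~\ref{lem:cubic}. Since $P$ is a homogeneous cubic polynomial,
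\[
P(\Rm)\le-c|\Rm'|^3+C\bigl(\sec_+|\Rm'|^2+\sec_+^3\bigr)\le-c'|\Rm|^3+C'\sec_+^3 .
\]
Insert this in \eqref{eq:a3}.
\end{proof}

One cannot expect every higher invariant to have a strict sign. On $\bbH^5$ the heat kernel on the diagonal is $(4\pi t)^{-5/2}e^{-4t}(1+\frac23t)$, so $a_6=0$ on closed hyperbolic $5$-manifolds. For the higher invariants we use only the following estimate, a form of the usual bootstrap \cite{BG,BPP}. It matters that its constant does not depend on the metric.

\begin{proposition}\label{prop:boot}
On every closed $n$-manifold, for $k\ge1$ and $0\le j\le k$,
\[
\int_M|\nabla^j\Rm|^{\frac{2k+4}{j+2}}\le C(n,k)\Bigl(|a_{k+2}|+\int_M|\Rm|^{k+2}\Bigr).
\]
\end{proposition}

\begin{proof}
Put $p_j=\frac{2k+4}{j+2}$, $X=\int|\nabla^k\Rm|^2$ and $Y=\int|\Rm|^{k+2}$. Hamilton's inequality \cite[\S12]{Ham} states that $\|\nabla S\|_{2r}^2\le C\|\nabla^2S\|_p\|S\|_q$ for tensors $S$, when $\frac1r=\frac1p+\frac1q\le1$, with $C$ independent of the metric. So the sequence $\|\nabla^j\Rm\|_{p_j}$ is logarithmically convex up to constants, and
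\begin{equation}\label{eq:interp}
\|\nabla^j\Rm\|_{p_j}\le C\,X^{\frac j{2k}}\,Y^{\frac{k-j}{k(k+2)}} .
\end{equation}
In particular $\int|\nabla^j\Rm|^{p_j}\le C(X+Y)$, and it remains to bound $X$.

By \cite{BGO}, there is $c_k>0$ such that
\[
(-1)^ka_{k+2}=c_k\int_M\bigl((k^2+3k+1)|\nabla^k\tau|^2+2|\nabla^k\rho|^2\bigr)+\mathcal E .
\]
Here $\mathcal E$ is a universal linear combination of integrals of contractions of $\nabla^{j_1}\Rm\otimes\dots\otimes\nabla^{j_m}\Rm$, with $m\ge3$ and $\sum(j_l+2)=2k+4$. After integrating by parts we may assume that all $j_l\le k$. By the second Bianchi identity, $X$ equals $\int(4|\nabla^k\rho|^2-|\nabla^k\tau|^2)$ plus terms of the same kind.

H\"older's inequality and \eqref{eq:interp} bound each such term by $CX^\mu Y^{1-\mu}$, with $\mu=(k+2-m)/k<1$. Young's inequality then gives $X\le C(|a_{k+2}|+Y)$.
\end{proof}

\section{Volume excess}

Let $\cM(\iota,V)$ be the class of closed $n$-manifolds with
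\[
\sec\le1,\qquad \inj\ge\iota,\qquad \Vol\le V,
\]
and set $r_0=\min(\iota,1)/10$. Balls of radius at most $r_0$ are convex and $\CAT(1)$; see \cite{BH}.

Let $\Theta(t,v)$ be the volume density in geodesic polar coordinates. By G\"unther's comparison theorem, $\Theta(t,v)/\sin^{n-1}t$ is at least $1$ and nondecreasing for $t\le r_0$. If $b(r)$ denotes the volume of a ball of radius $r$ in the unit sphere $\bbS^n$, the \textbf{excess}
\[
E(x,r)=\frac{\Vol B(x,r)}{b(r)}-1,\qquad 0<r\le r_0,
\]
is therefore nonnegative and nondecreasing in $r$. It is at most $V/b(r_0)$.

A small excess has two consequences. The first is the existence of almost Euclidean coordinates, given by distance functions. Results of this kind are familiar for spaces with curvature bounded above \cite{Nag,LN}.

\begin{lemma}\label{lem:chart}
For every $\eps>0$ there is $\eta=\eta(n,\eps)>0$ with the following property. If $M\in\cM(\iota,V)$, $r\le\min(\eta,r_0)$ and $E(y,r)\le\eta$ for all $y\in B(x,r)$, then there is a smooth embedding $\psi$ of the Euclidean ball of radius $\eta r$ into $M$ with $\psi(0)=x$ and $|\psi^*g-g_{\bbR^n}|\le\eps$.
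\end{lemma}

\begin{proof}
Rescale so that $r=1$ and $\sec\le\eta^2$. We write $o(1)$ for quantities that tend to zero with $\eta$.

Let $y\in B(x,1)$ and $\log_y=\exp_y^{-1}$. By Rauch's theorem, $\log_y$ is $(1+o(1))$-Lipschitz on $B(y,1)$. We claim that
\begin{equation}\label{eq:log}
|\log_ya-\log_ya'|=d(a,a')+o(1),\qquad a,a'\in B(y,\tfrac14).
\end{equation}
Let $s=d(a,a')/2$. The balls $B(a,s)$ and $B(a',s)$ are disjoint, lie in $B(y,1)$, and each has volume at least $\omega_ns^n-o(1)$. Their images lie in Euclidean balls $D$ and $D'$ of radius $s+o(1)$, centered at $\log_ya$ and $\log_ya'$. The rest of $B(y,1)$ covers the rest of the Euclidean unit ball. Hence
\[
\Vol B(y,1)\ge\omega_n+\Vol(D\cap D')-o(1).
\]
Since $E(y,1)\le\eta$, we get $\Vol(D\cap D')=o(1)$, which proves \eqref{eq:log}.

Take an orthonormal basis $e_j$ of $T_xM$, let $p_j=\exp_x(e_j/5)$, and consider the map $F=(d(p_j,\cdot)-\frac15)_{j=1}^n$. For $y\in B(x,3\eta)$, apply \eqref{eq:log} at $x$ and at $y$. It shows that the vectors $5\log_yp_j$ are orthonormal up to $o(1)$. Since $\nabla d(p_j,\cdot)=-\log_yp_j/|\log_yp_j|$ at $y$, the differential of $F$ is an isometry up to $o(1)$ throughout $B(x,3\eta)$. Lifting radial segments through $F$ gives a smooth right inverse $\psi$ on the ball of radius $\eta$. It is injective because $F\circ\psi=\Id$.
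\end{proof}

The second consequence is that the curvature is small on average, in a scale invariant sense.

\begin{lemma}\label{lem:morrey}
If $M\in\cM(\iota,V)$, $2r\le r_0$ and $E(y,2r)\le\eta\le1$ for all $y\in B(x,2r)$, then
\[
\int_{B(x,r)}|\Rm|\le C(n)\,(\eta+r^2)\,r^{n-2}.
\]
\end{lemma}

\begin{proof}
Along the geodesic $\gamma_v$ with unit initial velocity $v$, the equation for normal Jacobi fields is $-J''-J+QJ=0$. Here $Q\ge0$ and $\tr Q=n-1-\Ric(\gamma_v',\gamma_v')$. Let $G$ be the inverse of $-\partial_s^2-1$ on $[0,r]$ with Dirichlet conditions. It is a positive operator, with diagonal kernel $G(s,s)=\sin s\,\sin(r-s)/\sin r$. The Gelfand--Yaglom formula \cite{GY,LS} expresses the determinant of the Jacobi fields as a Fredholm determinant:
\[
\frac{\Theta(r,v)}{\sin^{n-1}r}=\det\bigl(1+Q^{1/2}GQ^{1/2}\bigr)\ge1+\int_0^rG(s,s)\tr Q(s)\,ds .
\]
The left side is nondecreasing in the radius, so its average over $v\in S_yM$ is at most $1+CE(y,2r)$.

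Now integrate over all unit vectors based in $B(x,2r)$. For $s\le r$, their images under the time $s$ geodesic flow include all unit vectors based in $B(x,r)$. The flow preserves the Liouville measure and $\tr Q\ge0$, so
\[
r^2\int_{B(x,r)}\bigl(n(n-1)-\tau\bigr)\le C\eta\Vol B(x,2r)\le C\eta r^n .
\]
Finally, $|\Rm|\le C(1+n(n-1)-\tau)$ by Lemma~\ref{lem:cubic} applied to $\Rm_1-\Rm$.
\end{proof}

\section{Curvature bounds when the excess is small}

In this section the dimension is arbitrary.

\begin{theorem}\label{thm:reg}
There is $\eta_1=\eta_1(n)>0$ with the following property. Consider a family in $\cM(\iota,V)$ on which each heat invariant is bounded. Suppose there is $r_1\in(0,r_0]$ such that $E(x,r_1)\le\eta_1$ at every point of every member. Then $\sup|\nabla^j\Rm|$ is bounded on the family for every $j\ge0$.
\end{theorem}

\begin{proof}
We write $C$ for constants depending only on $n$, and $C'$ for constants depending on the family. Take $\eta_1\le\eta(n,\frac12)$. By Lemma~\ref{lem:chart}, every point is the center of a chart of a fixed radius in which the metric is within a factor $2$ of the Euclidean one. By Lemma~\ref{lem:morrey} and the monotonicity of the excess, there is a fixed $r_2>0$, much smaller than the radius of the charts, such that the average of $|\Rm|$ over any coordinate ball of radius $r\le r_2$ is at most $C\eta_1r^{-2}$.

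We use a pointwise interpolation in the manner of Hedberg \cite{Hed}. The function $f=|\Rm|$ is Lipschitz, with $|df|\le|\nabla\Rm|$. In a chart, let $N(x)$ be the supremum of the averages of $|\nabla\Rm|$ over the balls of radius $r\le r_2$ centered at $x$. By the Poincar\'e inequality on dyadic balls, $f(x)$ differs from its average over the ball of radius $r$ by at most $CrN(x)$. Thus
\[
f(x)\le C\eta_1r^{-2}+CrN(x),\qquad 0<r\le r_2 .
\]
Choosing $r=\min\{r_2,(\eta_1/N(x))^{1/3}\}$ gives
\[
f(x)\le C\eta_1^{1/3}N(x)^{2/3}+C'.
\]

Fix $k=2n$ and $p=\frac{2k+4}3$, and note that $p>n$. Raise the last inequality to the power $k+2$ and apply the Hardy--Littlewood maximal theorem. Then sum over a cover by charts whose overlap is bounded in terms of $n$. Using Proposition~\ref{prop:boot} with $j=1$, we obtain
\[
\int_M|\Rm|^{k+2}\le C\eta_1^{\frac{k+2}3}\int_M|\nabla\Rm|^{p}+C'\le C\eta_1^{\frac{k+2}3}\int_M|\Rm|^{k+2}+C'.
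\]
If $\eta_1$ is small enough in terms of $n$, the first term on the right can be absorbed. So $\|\Rm\|_{k+2}$ and $\|\nabla\Rm\|_p$ are bounded. Since $p>n$, Morrey's inequality in the charts bounds $\sup|\Rm|$.

Now $\int|\Rm|^{k+2}$ is bounded for every $k$. By Proposition~\ref{prop:boot}, $\|\nabla^j\Rm\|_q$ is then bounded for every $j$ and every finite $q$. Morrey's inequality for the functions $|\nabla^j\Rm|$ finishes the proof.
\end{proof}

\section{Vanishing of the excess up to dimension six}

We now show that an $L^3$ bound on the curvature forces the excess to be small when $n\le6$. The first step is that almost Euclidean metrics whose curvature tends to zero in $L^1$ have a flat limit. Here $B_r$ is the ball of radius $r$ about the origin of $\bbR^n$.

\begin{lemma}\label{lem:flat}
There is $\eps_0=\eps_0(n)>0$ with the following property. Let $g_i$ be smooth metrics on $B_1$ with
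\[
|g_i-g_{\bbR^n}|\le\eps_0,\qquad \int_{B_1}|\Rm_{g_i}|\to0 .
\]
Assume that geodesics of length at most $\frac12$ starting in $B_{1/4}$ are minimizing. Then, along a subsequence, there is an embedding $\varphi:B_{1/100}\to\bbR^n$ such that
\[
d_{g_i}(a,a')\to|\varphi(a)-\varphi(a')|
\]
uniformly, and the volume measures of $g_i$ converge weakly to the pullback by $\varphi$ of Lebesgue measure.
\end{lemma}

\begin{proof}
For $z\in B_1$, transport an oriented $g_i$-orthonormal frame in parallel along the Euclidean rays from $z$. Its connection form $A$ satisfies
\[
|A(y)|\le C\int_0^1|\Rm|\bigl(z+s(y-z)\bigr)\,ds .
\]
Integrate in $y$ and $z$, changing variables in $y$ for $s\ge\frac12$ and in $z$ for $s\le\frac12$. This shows that $\|A\|_{L^1}\le C\|\Rm\|_{L^1}$ for some choice of $z$.

Let $A_i$ be the resulting connection form, and $\theta_i$ the dual coframe, viewed as an $\bbR^n$-valued $1$-form. The $\theta_i$ are uniformly bounded, and $d\theta_i=-A_i\wedge\theta_i\to0$ in $L^1$. The averaged homotopy operator $H$ of \cite{IL} satisfies $dH+Hd=\Id$. It is bounded on $L^1$, and from $L^q$ to $W^{1,q}$ for $1<q<\infty$. So
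\[
\theta_i=d\varphi_i+\beta_i,
\]
where $\varphi_i=H\theta_i$ is bounded in every $W^{1,q}$, and $\beta_i=Hd\theta_i$ tends to zero in $L^1$, hence in every $L^q$ with $q<\infty$.

Along a subsequence, $\varphi_i\to\varphi$ uniformly and $d_{g_i}$ converges uniformly to a distance $d$. As $\theta_i\rightharpoonup d\varphi$, the map $\varphi$ is $(1+\eps_0)$-Lipschitz. By weak continuity of Jacobians, the volume densities $\det\theta_i$ converge weakly to $\det d\varphi$. It remains to show that $\varphi$ is an isometry for $d$ on $B_{1/100}$; the statement on volumes then follows by a change of variables.

Along a unit speed geodesic $\gamma$ of $g_i$, the vector $\theta_i(\gamma')$ has derivative $-A_i(\gamma')\theta_i(\gamma')$. Hence, for $0\le t\le\frac12$,
\[
\bigl|\varphi_i(\gamma(t))-\varphi_i(\gamma(0))-t\,\theta_i(\gamma'(0))\bigr|\le C\int_0^{1/2}(|A_i|+|\beta_i|)(\gamma(s))\,ds .
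\]
By invariance of the Liouville measure, the right side tends to zero in $L^1$ as a function of the initial vector over $B_{1/4}$.

Fix $a\in B_{1/10}$ and a unit vector $u\in\bbR^n$. For each $\delta>0$, the initial vectors with $|\gamma(0)-a|<\delta$ and $|\theta_i(\gamma'(0))-u|<\delta$ have measure bounded below independently of $i$. So we can choose geodesics $\gamma_i$ with $\gamma_i(0)\to a$ and $\theta_i(\gamma_i'(0))\to u$, along which the right side tends to zero. They are minimizing, so a limit $\gamma$ satisfies
\begin{equation}\label{eq:rays}
d(a,\gamma(t))=t,\qquad \varphi(\gamma(t))=\varphi(a)+tu,\qquad 0\le t\le\tfrac12 .
\end{equation}

Let $S_a=\{y:|\varphi(y)-\varphi(a)|=d(a,y)\}$. By \eqref{eq:rays}, for $r\le\frac12$, the part of $S_a$ within distance $r$ of $a$ is mapped by $\varphi$ onto the Euclidean ball of radius $r$ about $\varphi(a)$.

Suppose that $\varphi(a)=\varphi(a')$ for $a,a'\in B_{1/10}$ with $r=d(a,a')>0$. Consider the part of $S_a$ within distance $2r$ of $a$, and the part of $S_{a'}$ at distance less than $r/2$ from $a'$. They are disjoint, since a common point would be at distance less than $r/2$ from both $a$ and $a'$. Both lie in the $d$-ball of radius $2r$ about $a$. Comparing Lebesgue measures gives
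\[
2^n+2^{-n}\le(1+C\eps_0)2^n,
\]
which is false for $\eps_0$ small. So $\varphi$ is injective on $B_{1/10}$.

Finally, for $a,a'\in B_{1/100}$, write $\varphi(a')=\varphi(a)+tu$ and take $\gamma$ as in \eqref{eq:rays}. Then $\gamma(t)\in B_{1/10}$, so injectivity gives $a'=\gamma(t)$. Hence $d(a,a')=t$.
\end{proof}

\begin{theorem}\label{thm:excess}
Let $3\le n\le6$, and consider a family in $\cM(\iota,V)$ on which $\int|\Rm|^3$ is bounded. Then $E(x,r)\to0$ as $r\to0$, uniformly over all points of all members.
\end{theorem}

\begin{proof}
Suppose not. Then there are members $M_i$, points $x_i\in M_i$ and radii $r_i\to0$ with $E(x_i,r_i)\ge\eta>0$.

We first choose a scale at which little happens. The functions $E(x_i,r)$ and $\int_{B(x_i,r)}|\Rm|^3$ are nondecreasing in $r$ and uniformly bounded, while the interval $[r_i,\sqrt{r_i}]$ has logarithmic length tending to infinity. So it contains a subinterval $[s_i/R_i,s_iR_i]$, with $R_i\to\infty$, over which the increments of both functions tend to zero.

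Divide all distances by $s_i$. This multiplies $\int|\Rm|^3$ by $s_i^{6-n}\le1$, which is the only place where we use $n\le6$. In the rescaled manifolds $\sec\le o(1)$ and $\inj\to\infty$, and balls of any fixed radius $R$ have volume comparable to $R^n$. Along a subsequence, $(M_i,x_i)$ therefore converges in the pointed Gromov--Hausdorff sense to a proper $\CAT(0)$ space $(Y,o)$. We may also assume that there is $\lambda\ge1+\eta$ such that, for every $R>0$,
\begin{equation}\label{eq:neck}
\Vol B(x_i,R)\to\lambda\omega_nR^n,\qquad \int_{B(x_i,R)\setminus B(x_i,1/R)}|\Rm|^3\to0 .
\end{equation}

\emph{The limit is flat away from $o$.} Let $\eta_0=\eta(n,\eps_0)$ be given by Lemmas~\ref{lem:chart} and~\ref{lem:flat}. Measuring radii in the rescaled metric, put
\[
\sigma_i(z)=\sup\{r\le1:E(z,r)\le\eta_0\}.
\]
Let $y\ne o$, $y_i\to y$ and $\delta=d(o,y)/4$. We claim that $\sigma_i$ is bounded below on $B(y_i,\delta)$, uniformly for large $i$.

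Otherwise, along a subsequence, the supremum of $(2\delta-d(z,y_i))/\sigma_i(z)$ over $z\in B(y_i,2\delta)$ tends to infinity. It is finite for each $i$, as $M_i$ is smooth. Choose $z_i$ at which this ratio takes a value $L_i$ that is at least half the supremum. Then $t_i=\sigma_i(z_i)\to0$, we have $E(z_i,t_i)=\eta_0$, and $\sigma_i\ge t_i/4$ on $B(z_i,L_it_i/2)$.

Rescale once more, so that $t_i=1$. By Lemma~\ref{lem:chart}, every point at bounded distance from $z_i$ is the center of an $\eps_0$-Euclidean chart of a fixed radius. By \eqref{eq:neck} and $n\le6$, the curvature tends to zero in $L^3$ on these charts, hence in $L^1$. By Lemma~\ref{lem:flat}, a subsequence of $(M_i,z_i)$ converges, together with its volume measures, to a complete flat $n$-manifold. This limit is $\CAT(0)$, so it is $\bbR^n$. But then the excess of the unit ball about $z_i$ tends to zero, whereas it equals $\eta_0$. This proves the claim.

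Given the claim, Lemmas~\ref{lem:chart} and~\ref{lem:flat} apply near $y_i$. So $Y\setminus\{o\}$ is a flat Riemannian $n$-manifold, and the volume measures converge to its Riemannian measure. By \eqref{eq:neck} no volume concentrates at $o$, and
\begin{equation}\label{eq:vol}
\Vol B(o,R)=\lambda\omega_nR^n\qquad\text{for all }R>0 .
\end{equation}

\emph{The limit is a cone.} Let $f=\frac12d(o,\cdot)^2$. Since $Y$ is $\CAT(0)$, the distribution $\Hess f-g$ is a nonnegative matrix valued measure on $Y\setminus\{o\}$. Also $|df|^2=2f$ almost everywhere. For $\chi\in\CI_c((0,\infty))$, \eqref{eq:vol} gives
\[
\int\chi(f)\,\tr\Hess f=-\int2f\chi'(f)=n\int\chi(f).
\]
So this nonnegative measure has zero trace, and $\Hess f=g$. Therefore $f$ is smooth, and $Y\setminus\{o\}$ is the Riemannian cone $dr^2+r^2g_N$ over the compact manifold $N=\{d(o,\cdot)=1\}$.

As the cone is flat, $N$ has constant curvature $1$. It is connected, being a Hausdorff limit of geodesic spheres in the $M_i$. Since $\dim N\ge2$, it is a quotient of $\bbS^{n-1}$. Hence $\lambda=\Vol(N)/\Vol(\bbS^{n-1})\le1$, contradicting $\lambda\ge1+\eta$.
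\end{proof}

\section{Compactness of relatively isospectral families}

In all three theorems we work with the closed manifolds $\widehat M_i$ of Lemma~\ref{lem:double}. They have the same heat invariants, and in particular the same volume. The next lemma takes us back to the $M_i$.

\begin{lemma}\label{lem:back}
Suppose that the $\widehat M_i$ have a uniform lower bound on the injectivity radius and uniform bounds on each $\nabla^j\Rm$. Then the family $(M_i,g_i)$ is precompact.
\end{lemma}

\begin{proof}
The volume is fixed, so the number of components and their diameters are bounded. By the Cheeger--Gromov theorem, along a subsequence there are diffeomorphisms $\Phi_i:\widehat M\to\widehat M_i$ that pull the metrics back to a smoothly convergent sequence. If $\cU_\infty=\emptyset$, then $\widehat M_i$ consists of two copies of $M_i$ and we are done.

Otherwise, let $K_i'=M_i\setminus\cU_\infty'$, and let $Z\subset\cU_\infty$ be a thin compact two-sided collar of $\partial\cU_\infty'$. It embeds isometrically in each $\widehat M_i$, through the first copy, by a map $j_i$. The maps $\Phi_i^{-1}\circ j_i$ are isometric for a convergent sequence of metrics, so a subsequence converges smoothly to an immersion $j$. This immersion is injective, because $j_i$ extends to a fixed neighborhood of $Z$.

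After composing the $\Phi_i$ with diffeomorphisms tending to the identity, we may assume that $\Phi_i\circ j=j_i$. Then $K=\Phi_i^{-1}(K_i')$ is the union of the regions lying on the inner side of $j(\partial\cU'_\infty)$, so it does not depend on $i$. Glue $K$ to $\cU_\infty'$ along $Z$ to form $M$, and let $\phi_i$ be $\Phi_i$ on $K$ and the identity on $\cU'_\infty$.
\end{proof}

Assume now that $\sec\le\kappa$ on every $K_i$. Then the $\widehat M_i$ also have a common upper curvature bound, which we normalize to $1$ by rescaling them all by one constant. By Proposition~\ref{prop:inj} they lie in a single class $\cM(\iota,V)$.

\begin{proof}[Proof of Theorem~\ref{thm:all}]
A precompact family has $\vartheta=1$. Conversely, take $\eta(n)=\eta_1(n)$ and suppose that $\vartheta<1+\eta(n)$. The points of $\widehat M_i$ not accounted for in $\vartheta$ have small neighborhoods independent of $i$. So there is $r_1>0$ such that $E(x,r_1)\le\eta_1$ on every $\widehat M_i$. Theorem~\ref{thm:reg} and Lemma~\ref{lem:back} give precompactness.
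\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $a_3$ and the volume are fixed and $\sec_+\le1$, Proposition~\ref{prop:L3} bounds $\int_{\widehat M_i}|\Rm|^3$. By Theorem~\ref{thm:excess}, the excess tends to zero uniformly with the radius. So $\vartheta=1$, and Theorem~\ref{thm:all} applies.
\end{proof}

\begin{corollary}\label{cor:GH}
Let $M_i$ be isospectral closed $n$-manifolds with $\sec\le\kappa$, where $n\ge2$ is arbitrary. If they converge in the Gromov--Hausdorff sense to a smooth Riemannian $n$-manifold, then they converge to it in $\CI$, up to diffeomorphisms.
\end{corollary}

\begin{proof}
For $r$ small and $i$ large, every ball $B(y,r)\subset M_i$, rescaled to unit size, is as close as we like to the Euclidean unit ball. The map $\log_y$ sends it onto that ball and is almost $1$-Lipschitz. A $1$-Lipschitz map of a compact metric space onto itself is an isometry, so by compactness $\log_y$ satisfies \eqref{eq:log}. This is all that the construction of the charts in Lemma~\ref{lem:chart} requires. Thus for each $\eps>0$ there are $\eps$-Euclidean charts of a uniform radius, and $\vartheta=1$. By Theorem~\ref{thm:all}, every subsequence has a smoothly convergent subsequence, and its limit is isometric to the Gromov--Hausdorff limit.
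\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:int}]
The condition is clearly necessary. Conversely, if it holds, Proposition~\ref{prop:L3} bounds $\int_{\widehat M_i}|\Rm|^3$. Suppose that $Q_i=\max_{\widehat M_i}|\Rm|\to\infty$ along a sequence, and multiply the metrics by $Q_i$. Then $\max|\Rm|=1$, and Proposition~\ref{prop:inj} gives $\inj\ge c>0$ for the new metrics. So normal coordinates are uniformly bi-Lipschitz on balls of a fixed radius.

Let $k=2n$ and $p=\frac{2k+4}3>n$. The rescaling multiplies $\int|\Rm|^3$ by $Q_i^{n/2-3}$ and $a_{k+2}$ by $Q_i^{n/2-k-2}$. Since $n\le5$, both quantities tend to zero, and hence so does $\int|\Rm|^{k+2}$. By Proposition~\ref{prop:boot}, $\|\nabla\Rm\|_p\to0$. Morrey's inequality now gives $\max|\Rm|\to0$, a contradiction.

The curvature of the original $\widehat M_i$ is therefore bounded, and so is the injectivity radius from below. Rauch's theorem gives $\vartheta=1$, and Theorem~\ref{thm:all} completes the proof.
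\end{proof}

\end{document}
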